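\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\sh}{\mathsf h}
\newcommand{\cO}{\mathcal O}
\newcommand{\Pw}{\mathcal P_W}
\newcommand{\Mon}{\mathscr P}
\newcommand{\QW}{\mathscr Q}
\newcommand{\sF}{\mathsf F}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sM}{\mathsf M}
\newcommand{\sMv}{\check{\mathsf M}}
\newcommand{\pr}{\mathsf p}
\newcommand{\bU}{\mathbf U}
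\newcommand{\bL}{\mathbf L}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\coker}{coker}

\title[Pure braid group actions at a complex parameter]{Pure braid group actions on category $\cO$ at an arbitrary complex parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a symmetrisable Kac--Moody algebra. For a formal deformation parameter, Appel and Toledano Laredo expressed the monodromy of the Casimir connection on category $\cO$ through quantum Weyl group operators. We prove such a description for every non--zero complex parameter and every module, resonant weights and roots of unity included. It is given by an exact functor from the classical to the quantum category $\cO$. We show that this functor is fully faithful on the modules with a given generalised Casimir eigenvalue, and characterise their image by the vanishing of homology and cohomology in explicit weights. In particular, we determine the monodromy on all Verma modules and all simple highest weight modules.
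\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a symmetrisable Kac--Moody algebra with Cartan subalgebra $\h$, Weyl group $W$ and pure braid group $\Pw$. For any $\g$--module $V$ in category $\cO$ and any $\sh\in\IC$, the normally ordered Casimir connection
\begin{equation}\label{eq:casimir}
d-\sh\sum_{\alpha>0}\frac{d\alpha}{\alpha}\,\mathcal K_\alpha,
\qquad\qquad \mathcal K_\alpha=\sum_a e^{(a)}_{-\alpha}e^{(a)}_\alpha,
\end{equation}
is flat \cite{FMTV,MTL}. Its monodromy is an action $\Mon_\sh$ of $\Pw$ on $V$. Appel and Toledano Laredo \cite{AT} constructed a normally ordered quantum Weyl group action $\QW$ of $\Pw$ on category $\cO$ for $U_\hbar\g$. They proved that its value on the Etingof--Kazhdan quantisation of $V$ is equivalent to the Taylor series of $\Mon_\sh$ at $\sh=0$. This extended the corresponding theorems for integrable modules \cite{TL,AT2}.

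In this paper we compute $\Mon_\sh$ itself, for every $\sh\neq0$ and every $V$.

\subsection{}
The difficulty is resonance. Set $c(\nu)=\frac12(\nu,\nu+2\rho)$, and let $\cO^c\subset\cO$ consist of the modules on which the Casimir operator has generalised eigenvalue $c$. If $V\in\cO^c$, the sum of the residues $\sh\mathcal K_\alpha$ has the single eigenvalue $\sh(c-c(\nu))$ on the weight space $V[\nu]$. Call $\nu$ \emph{resonant} if this number is a non--zero integer. Resonant weights occur for every $\sh\ne0$. For rational $\sh$, they already occur in integrable modules.

In their presence, the obvious specialisation of the formal theorem is false. Even for $\mathfrak{sl}_3$ and irrational $\sh$, the monodromy on a Verma module $M(\lambda)$ need not be the action $\QW$ on the quantum Verma module. In fact, it is not determined by $q=e^{\pi\iota\sh}$ and $q^\lambda$, where $\iota=\sqrt{-1}$ (see \ref{ss:example}). What is missing is the \emph{sign} of the integers $\sh(c-c(\nu))$.

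\subsection{}\label{ss:main}
Let $U_\sh$ be the quantum group at $q=e^{\pi\iota\sh}$. If $\sh\notin\IQ$, this is the Drinfeld--Jimbo algebra. If $\sh\in\IQ$, it is the mixed form, with divided powers of the $F_i$ when $\sh>0$ and of the $E_i$ when $\sh<0$ (see \ref{ss:mixed}). Let $\cO_\sh$ be its category $\cO$. Define $\cO^c_\sh\subset\cO_\sh$ to be the full subcategory of modules $N$ such that, for $j=0,1$,
\begin{equation}\label{eq:window}
\begin{aligned}
H^j(U_\sh^+,N)[\nu]&=0\qquad\text{unless}\quad \sh(c-c(\nu))\in\IZ_{\geq0},\\
H_j(U_\sh^-,N)[\nu]&=0\qquad\text{unless}\quad \sh(c-c(\nu))\in\IZ_{\leq0}.
\end{aligned}
\end{equation}

\begin{theorem}
Let $\g$ be a symmetrisable Kac--Moody algebra and $\sh\in\IC^\times$.
\begin{enumerate}
\item The operators $\QW(p)$, $p\in\Pw$, specialise to an action of $\Pw$ on every module in $\cO_\sh$.
\item There is an exact functor $\sF_\sh:\cO\to\cO_\sh$ which is the identity on underlying $\h$--modules, and such that
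\[\Mon_\sh(p)|_V=\QW(p)|_{\sF_\sh(V)}\]
for all $V\in\cO$ and $p\in\Pw$.
\item For every $c\in\IC$, $\sF_\sh$ restricts to an equivalence of categories $\cO^c\to\cO^c_\sh$.
\end{enumerate}
\end{theorem}

Every object of $\cO$ is a direct sum of objects of the $\cO^c$, so (3) describes all the monodromy representations in terms of $U_\sh$ alone. We do not require $\h$ to act semisimply. Parts (1) and (2) therefore extend, by taking unions, to the category $\cO_\infty$ considered in \cite{AT}. For $V=M(\lambda)$ or $L(\lambda)$, Corollary \ref{ss:hw} constructs $\sF_\sh(V)$ by an explicit algebraic recursion. We do not address tensor structures on $\sF_\sh$.

\subsection{}
The proof takes the formal theorems of \cite{AT,AT2} as input. It also uses the observation of Toledano Laredo and Xu \cite{TLX} that the $R$--matrix is a Stokes matrix of the dynamical KZ equation. For $\mathfrak{gl}_n$, Xu \cite{Xu} used Stokes matrices to construct representations of the quantum group at numerical $q$, including roots of unity. For integrable modules, specialisation to irrational $\sh$ is conjectured in \cite[\S1.2]{AT2}, and a microlocal formulation at roots of unity is proposed in \cite{FS}. The generic periodicity of the monodromy in the parameters is discussed by Etingof and Varchenko \cite{EV}.

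Mixed quantum groups were introduced by Gaitsgory \cite{Ga} for $\dim\g<\infty$, and their category $\cO$ is studied in \cite{Si,Lo}. Away from small roots of unity, Chen and Fu \cite{CF} proved his conjecture that it is derived equivalent to a category of modules over the affinisation of $\g$. In that setting we expect $\sF_\sh$ to correspond to induction from $\g$, but this is neither used nor proved here.

\subsection{}
The argument has three steps. First, Stokes matrices are entire in the parameter, so the formal action of the quantum group is meromorphic. Second, Liouville's theorem compares quantum and classical singular vectors, and this is where the sign of $\sh(c-c(\nu))$ enters. Third, we extend the comparison to all cohomological degrees. To do so, we shift $(\sh,\sh\lambda)$ by integers. This leaves the quantum group unchanged, while the signs flip one wall at a time. The same induction identifies the integral form which acts at a root of unity.

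The third step is close in spirit to the mutations used by Bezrukavnikov \cite{Be}. We build modules one weight at a time, in the manner of MacPherson and Vilonen \cite{MV}.

\subsection{Outline of the paper}
Section \ref{s:km} fixes notation. Section \ref{s:stokes} proves convergence, and Section \ref{s:regular} constructs $\sF_\sh$. Section \ref{s:trunc} collects elementary facts on truncated modules. These are used in Section \ref{s:comparison} to compare classical and quantum cohomology, and in Section \ref{s:main} to complete the proof of Theorem \ref{ss:main}.

\section{Kac--Moody algebras and quantum groups}\label{s:km}

\subsection{Kac--Moody algebras \cite{Kac}}
Let $\g=\n^-\oplus\h\oplus\n^+$ have Chevalley generators $e_i,f_i,h_i$, simple roots $\alpha_i$, root lattice $\sQ\supset\sQ_+$, and an invariant form with $(\alpha_i,\alpha_i)=2d_i\in2\IZ_{>0}$.\footnote{As in \cite{AT}, the realisation $\h$ is taken to be diagrammatic in the sense of \cite[\S2.4]{AT2}. This imposes no condition on the Cartan matrix.} Let $t_i\in\h$ correspond to $\alpha_i$, and choose $\rho$ with $(\rho,\alpha_i)=d_i$. For $\beta\in\sQ$,
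\begin{equation}\label{eq:c}
c(\lambda)-c(\lambda-\beta)=(\lambda,\beta)+(\rho,\beta)-\tfrac12(\beta,\beta)\in(\lambda,\beta)+\IZ.
\end{equation}
Fix $x_0\in\h$ such that the $\alpha_i(x_0)$ are positive and linearly independent over $\IQ$. The monodromy of \eqref{eq:casimir} is based at $x_0$, with the conventions of \cite[\S5]{AT}.

\subsection{Category $\cO$}\label{ss:O}
A $\g$--module $V$ is in $\cO$ if it is a direct sum of finite--dimensional generalised weight spaces $V[\nu]$, with $\nu$ in a finite union of cones $\lambda-\sQ_+$. Such a module splits according to cosets of $\sQ$, and we treat one coset at a time. We write $M(\lambda)$, $M^\vee(\lambda)$, $L(\lambda)$ for the Verma, dual Verma and simple modules, and $m_\lambda$ for a highest weight vector. The Casimir operator $C$ is normalised to act on them by $c(\lambda)$. Then
\[\Omega=\Delta(C)-C\otimes1-1\otimes C\]
is the canonical tensor of the form. Its component in $\h\otimes\h$ is denoted by $\Omega_0$.

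\subsection{The quantum group \cite{Lu}}\label{ss:qg}
Let $\bU=\bU^-\otimes\bU^0\otimes\bU^+$ be the quantum group over $\IC(v)$, with generators $E_i,F_i$ and $K_i^{\pm1}=v^{\pm t_i}$. The component $\bU^\pm_\beta$ of weight $\pm\beta$ has its classical dimension. Set $v_i=v^{d_i}$ and $\bar E_i=(v_i-v_i^{-1})E_i$. The Drinfeld algebra $\bD\supset\bU$ is spanned by the homogeneous series $\sum_{\beta\in\sQ_+}u_\beta$ with $u_\beta\in\bU^-\bU^0\bU^+_\beta$. We use the following facts.

\begin{enumerate}
\item[(Q1)] There are linear maps $r_i,{}_ir:\bU^-\to\bU^-$ with $[\bar E_i,x]=K_i\,{}_ir(x)-r_i(x)K_i^{-1}$. Each $x\in\bU^-$ is uniquely of the form $\sum_nx_nF_i^{(n)}$ with $r_i(x_n)=0$, and $r_i(x_nF_i^{(n)})=v_i^{n-1}x_nF_i^{(n-1)}$ \cite[3.1.6, 38.1]{Lu}.
\item[(Q2)] The $R$--matrix is $v^{\Omega_0}\Theta$, where $\Theta=\sum_\beta\Theta_\beta$ is the element $\bar\Theta$ of \cite[4.1]{Lu}. In particular,
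\[\Theta_{n\alpha_i}=v_i^{n(n-1)/2}F_i^{(n)}\otimes\bar E_i^n.\]
Each $\Theta_\beta\in\bU^-_\beta\otimes\bU^+_\beta$ is the canonical element of a perfect pairing $\langle y,x\rangle$, $y\in\bU^+_\beta$, $x\in\bU^-_\beta$. Up to a power of $v$ depending on $\beta$, $\langle y,x\rangle$ is the coefficient of $\prod K_i^{b_i}$ in the $\bU^0$--component of $yx$, where $\beta=\sum b_i\alpha_i$. This follows from (Q1) and \cite[1.2.11, 1.2.13]{Lu}.
\item[(Q3)] The quantum Casimir $\bC\in\bD$ has weight zero and leading term $1$. It satisfies $\bC F_i=F_iK_i^2\bC$ and $E_i\bC=K_i^2\bC E_i$ \cite[6.1]{Lu}.
\end{enumerate}

Let $\bC_i$ be the element $\bC$ for the subalgebra generated by $E_i,F_i,K_i^{\pm1}$, and let $T_i,T_w$ be Lusztig's symmetries. The group $\Pw$ is generated by the braids $S_wS_i^2S_w^{-1}$ with $w\alpha_i>0$. The normally ordered quantum Weyl group action is the homomorphism \cite[\S\S4.5--4.7]{AT}
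\[\QW:\Pw\to\bD^\times,\qquad\qquad\QW(S_wS_i^2S_w^{-1})=T_w(\bC_i).\]

\subsection{The algebra $U_\sh$}\label{ss:mixed}
Let $\tau$ be a complex variable, and set $\hbar=2\pi\iota\tau$ and $v=e^{\pi\iota\tau}$. Given $\sh\ne0$, let $\sR$ be the discrete valuation ring of germs of holomorphic functions at $\tau=\sh$, and $\IK\supset\IC(v)$ its field of fractions. A subscript $\sR$ or $\IK$ denotes extension of scalars.

If $\sh\notin\IQ_{\le0}$, let $\bL^-\subset\bU^-_\IK$ be the $\sR$--algebra generated by the $F_i^{(n)}$, and $\bL^+\subset\bU^+_\IK$ the lattice dual to it under $\langle\cdot,\cdot\rangle$. Set
\begin{equation}\label{eq:L}
\bL=\bL^-\otimes\sR[K_i^{\pm1}]\otimes\bL^+,\qquad U_\sh=\bL\otimes_\sR\IC,\qquad U_\sh^\pm=\bL^\pm\otimes_\sR\IC.
\end{equation}
It will follow from \ref{ss:criterion} and \ref{ss:comparison} that $\bL$ is an algebra. If $\sh\in\IQ_{<0}$, define $\bL$ as the image of the form at $-\sh$ under the anti--isomorphism
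\[\varpi:\qquad E_i\leftrightarrow F_i,\qquad K_i\mapsto K_i^{-1},\qquad\tau\mapsto-\tau.\]

An object of $\cO_\sh$ is a $U_\sh$--module with an action of $\h$ which is compatible with the weight grading of $U_\sh$, satisfies the conditions of \ref{ss:O}, and is such that $K_i=\exp(\pi\iota\sh t_i)$.

\subsection{Homology and cohomology}\label{ss:bar}
Let $U^\pm$ be either $U\n^\pm$ or $U_\sh^\pm$, with augmentation ideal $U^\pm_{>0}$. For $N$ in the corresponding category $\cO$, we abbreviate
\[H^j(N,\nu)=H^j(U^+,N)[\nu],\qquad\qquad H_j(N,\nu)=H_j(U^-,N)[\nu].\]
These are computed by the finite--dimensional bar complexes
\begin{align*}
C^j&=\bigoplus\Hom\bigl(U^+_{\beta_1}\otimes\cdots\otimes U^+_{\beta_j},\,N[\nu+\beta_1+\cdots+\beta_j]\bigr),\\
C_j&=\bigoplus U^-_{\beta_1}\otimes\cdots\otimes U^-_{\beta_j}\otimes N[\nu+\beta_1+\cdots+\beta_j],
\end{align*}
where the sums are over $\beta_1,\dots,\beta_j>0$. The module $N$ embeds in the coinduced module $\bigoplus_\beta\Hom(U^+_\beta,N)$, which has no higher cohomology. It is also a quotient of the induced module $U^-\otimes N$, which has no higher homology.

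\section{Stokes matrices}\label{s:stokes}

\subsection{Canonical solutions \cite{BJL,Sib}}\label{ss:liouville}
Let $X$ be a finite--dimensional vector space and $A,B\in\End(X)$. Assume that $A$ is semisimple, and that the differences of its eigenvalues are real. Assume also that the block diagonal part $B_0$ of $B$ has a single eigenvalue on each eigenspace of $A$. Then the equation
\begin{equation}\label{eq:ode}
\frac{dY}{dz}=\Bigl(A+\frac Bz\Bigr)Y
\end{equation}
has unique fundamental solutions $G_\pm=\Phi_\pm(z)z^{B_0}e^{zA}$ on the sectors $|\arg z\mp\pi/2|<\pi$ such that $\Phi_\pm\to1$ as $z\to\infty$ in closed subsectors. In a holomorphic family of such $B$, the $G_\pm$ vary holomorphically and the convergence is locally uniform. Define the Stokes matrices by
\[G_-(z)=G_+(z)\,\sS\quad(\arg z=0),\qquad G_+(e^{2\pi\iota}z)=G_-(z)\,\sS'\quad(\arg z=-\pi).\]
The operator $\sS-1$ strictly lowers the eigenvalues of $A$.

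\begin{lemma}
Let $(X,A,B)$ and $(\tilde X,\tilde A,\tilde B)$ be two such systems, and let $f:X\to\tilde X$ intertwine $A,B_0,\sS,\sS'$ with their counterparts. Assume that $b-\tilde b\notin\IZ_{>0}$ for all eigenvalues $b$ of $B$ and $\tilde b$ of $\tilde B$. Then $fB=\tilde Bf$.
\end{lemma}

\begin{proof}
The functions $\tilde G_\pm fG_\pm^{-1}=\tilde\Phi_\pm f\Phi_\pm^{-1}$ glue to a holomorphic function $P$ on $\mathbb P^1\setminus\{0\}$ with $P(\infty)=f$. It satisfies
\[zP'=(z\tilde A+\tilde B)P-P(zA+B),\]
and is meromorphic at the regular singular point $0$. If $P$ had a pole of order $m>0$ with leading coefficient $P_m$, then $\tilde BP_m-P_mB=-mP_m$, contrary to the assumption. Thus $P=f$, and the equation gives the result.
\end{proof}

\subsection{The dynamical KZ equation}
Let $V_1,V_2\in\cO$. On each generalised weight space of $V_1\otimes V_2$, consider \eqref{eq:ode} with $A=x_0\otimes1$ and $B=\tau\Omega$. The nilpotent part of $A$ commutes with $\Omega$, and only contributes a factor to $e^{zA}$. By the choice of $x_0$, $B_0=\tau\Omega_0$ and \ref{ss:liouville} applies. Hence $\sS$ is an entire function of $\tau$.

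If $Y$ is a solution on $V_2\otimes V_1$, then $e^{z\Delta(x_0)}Y^{21}(e^{\pi\iota}z)$ is a solution on $V_1\otimes V_2$. This operation takes $G_+$ to $G_-v^{\Omega_0}$. Applying it twice gives
\begin{equation}\label{eq:S'}
\sS'=v^{\Omega_0}\,\sS^{21}\,v^{\Omega_0}.
\end{equation}
For small $\tau$, let $G_0=(1+O(z))z^{\tau\Omega}$ be the canonical solution at $0$, and set $J_\pm=G_0^{-1}G_\pm$. The same operation takes $G_0$ to $G_0v^\Omega$, so $J_+^{21}=v^{-\Omega}J_-v^{\Omega_0}$. Since $\sS=J_+^{-1}J_-$, we obtain, as in \cite{TLX},
\begin{equation}\label{eq:RS}
(J_-^{21})^{-1}v^\Omega J_-=v^{\Omega_0}\sS,\qquad\qquad(J_+^{21})^{-1}v^\Omega J_+=\sS^{21}v^{\Omega_0}.
\end{equation}

\subsection{The formal monodromy theorem}\label{ss:formal}

\begin{theorem}[Appel--Toledano Laredo]
For $V\in\cO$, there is an action of $U_\hbar\g$ on $V[\![\tau]\!]$ which is natural in $V$, extends the action of $\h$, deforms that of $\g$, and has the following properties.
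\begin{enumerate}
\item The $R$--matrix acts by $(J^{21})^{-1}v^\Omega J$, where $J$ is one of $J_\pm$.
\item $\QW(p)$ acts by the Taylor series of $\Mon_\tau(p)$.
\item If $V$ is integrable, $T_i$ acts by the equivariant monodromy of $S_i$, up to an exponential in $\tau$ on each weight space. In particular, it is an entire function of $\tau$ with invertible values.
\end{enumerate}
\end{theorem}

Parts (1) and (3) are contained in the equivalence of braided (pre--)Coxeter categories \cite[Thm.~22.1]{AT2}, as recalled in \cite[\S6.9 and Thm.~7.4]{AT}. Part (2) is \cite[Thm.~8.2]{AT}. These results are stated at a point at infinity $\mathcal F$. We have moved them to $x_0$ by conjugating with the De Concini--Procesi solution $G_{\mathcal F}(x_0)$.

\subsection{Convergence}\label{ss:convergence}
We normalise the action in two steps. For each of the usual conventions for the coproduct, the $R$--matrix is conjugate under a power of $v^{\Omega_0}$ to $v^{\Omega_0}\Theta$ or to its flip. By \eqref{eq:RS} and the triangularity of $\sS$, we get $\sS=\Ad(v^{a\Omega_0})\Theta$ for some constant $a$. On operators of weight zero, $\Ad(v^{a\Omega_0})=\Ad(g\otimes g)$, where $g$ is the function $v^{-a(\nu,\nu)/2}$ of the weight. After conjugating the action by $g$, which preserves (2) and (3), we therefore have
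\begin{equation}\label{eq:S=Theta}
\sS=\Theta.
\end{equation}

Next, define $a_i\in1+\tau\IC[\![\tau]\!]$ by $F_im_0=a_if_im_0$ in $M(0)$, and replace $E_i,F_i$ by $a_iE_i,a_i^{-1}F_i$. This preserves (2) and \eqref{eq:S=Theta}, and multiplies $T_i$ by $a_i^{-\nu(h_i)}$ on $V[\nu]$. From now on,
\begin{equation}\label{eq:norm}
F_im_0=f_im_0\qquad\text{in }M(0).
\end{equation}

\begin{proposition}
There are non--zero entire functions $b_i(\tau)$ such that $\bar E_i$ and $b_iF_i$ act on every $V\in\cO$ by entire functions of $\tau$. On $M(\lambda)$ and $M^\vee(\lambda)$, they are entire in $(\tau,\lambda)$.
\end{proposition}

\begin{proof}
By \eqref{eq:S=Theta}, $F_i\otimes\bar E_i$ is a homogeneous component of $\sS$, hence is entire. Evaluating it on $M(0)\otimes V$ and using \eqref{eq:norm} gives the claim for $\bar E_i$. Evaluating it on $V\otimes M^\vee(0)$ gives the claim for $F_i$, with $b_i$ the matrix coefficient of $\bar E_i:M^\vee(0)[-\alpha_i]\to M^\vee(0)[0]$. The latter is non--zero because $E_i$ deforms $e_i$. Finally, $\Omega$ is polynomial in $\lambda$, and $A$ depends on $\lambda$ at most through an additive scalar.
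\end{proof}

\section{Regular operators}\label{s:regular}

In this section, $\sh\ne0$ is arbitrary. A weight is \emph{generic} if it avoids a suitable countable union of affine hyperplanes.

\subsection{The lattices $\bL^\pm$}\label{ss:lattices}
By analytic continuation, $\bU_\IK$ and its Drinfeld algebra $\bD_\IK$ act on $V_\IK$ for every $V\in\cO$. The identities $\sS=\Theta$ and $\Mon_\tau=\QW$ continue to hold. Call an element of $\bD_\IK$ \emph{regular} if it preserves $V_\sR$ for all $V\in\cO$.

\emph{Until the end of Section \ref{s:comparison}, $\bL^\pm$ denotes the algebra of regular elements of $\bU^\pm_\IK$, and $U_\sh,\cO_\sh$ are defined from it as in \ref{ss:mixed}.} Theorem \ref{ss:comparison} will show that the two definitions agree for $\sh\notin\IQ_{\le0}$.

By Proposition \ref{ss:convergence}, $\bL^\pm$ spans $\bU^\pm_\IK$. The natural maps
\[\bU^-_{\IK,\beta}\to M(\lambda)[\lambda-\beta]_\IK,\qquad\qquad\bU^+_{\IK,\beta}\to M^\vee(\lambda)[\lambda-\beta]^*_\IK\]
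are isomorphisms, since they deform isomorphisms at $\tau=0$. Thus each $\bL^\pm_\beta$ is a lattice. Moreover, $\sS=\Theta$ is entire. Taking a matrix coefficient of $\Theta_\beta$ in one tensor factor therefore gives an element of $\bL^\pm_\beta$ in the other.

\subsection{Singular vectors and morphisms}\label{ss:key}

\begin{proposition}
Let $V,V'\in\cO^c$ and $k=\sh(c-c(\nu))$.
\begin{enumerate}
\item If $k\notin\IZ_{>0}$, a vector in $V[\nu]$ is killed by $U^+_{\sh,>0}$ if and only if it is killed by $\n^+$.
\item If $k\notin\IZ_{<0}$, then $(U^-_{\sh,>0}V)[\nu]=(\n^-V)[\nu]$.
\item Any $\h$--linear map $\phi:V\to V'$ which commutes with $U^\pm_\sh$ commutes with $\g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda$ be generic, and consider the dynamical KZ equation at $\tau=\sh$ on $X=(M(\lambda)\otimes V)[\lambda+\nu]$. The module $M(\lambda)\otimes V$ is induced from $\IC_\lambda\otimes V$. The eigenvalues of $\sh\Omega$ on $X$ are therefore among the numbers
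\begin{equation}\label{eq:eigen}
\sh\bigl(c(\lambda+\mu)-c(\lambda)-c\bigr)=\sh(\lambda,\mu)-\sh(c-c(\mu)),\qquad\mu\geq\nu.
\end{equation}

(1) Let $Z\subset V[\nu]$ be the $\h$--submodule killed by $U^+_{\sh,>0}$. By \ref{ss:lattices}, $\sS$ fixes $m_\lambda\otimes Z$. So does $\sS^{21}$, because $m_\lambda$ is a highest weight vector. Endow $m_\lambda\otimes Z$ with the system $A=\lambda(x_0)$, $B=\sh\Omega_0$. By \eqref{eq:S'}, its inclusion in $X$ intertwines $A,B_0,\sS,\sS'$.

As $\lambda$ is generic, the difference between $\sh(\lambda,\nu)$ and \eqref{eq:eigen} can only be an integer when $\mu=\nu$, in which case it equals $k$. Lemma \ref{ss:liouville} gives $\Omega=\Omega_0$ on $m_\lambda\otimes Z$. Hence $f_im_\lambda\otimes e_iZ=0$ for all $i$. Conversely, a vector killed by $\n^+$ generates a $\g$--submodule with weights $\le\nu$, which is stable under $U^\pm_\sh$ by naturality.

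(2) Let $Z=V[\nu]/(U^-_{\sh,>0}V)[\nu]$, and apply the lemma to the projection $f:X\to m_\lambda\otimes Z$. It satisfies $f\sS=f=f\sS^{21}$, and the only possible integral difference of eigenvalues is $-k$. Thus $f\Omega=\Omega_0f$. Evaluating on $f_im_\lambda\otimes V[\nu+\alpha_i]$ shows that $f_iV[\nu+\alpha_i]$ maps to zero in $Z$. For the other inclusion, apply naturality to the $\g$--submodule generated by the weights $>\nu$.

(3) The map $1\otimes\phi$ intertwines $A,B_0,\sS,\sS'$, and no two of the numbers \eqref{eq:eigen} differ by a non--zero integer. It therefore commutes with $\Omega$. Taking matrix coefficients between $m_\lambda$ and $f_im_\lambda$ shows that $\phi$ commutes with $e_i$ and $f_i$.
\end{proof}

\subsection{Duality}\label{ss:duality}
We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] If $g\in\IK[K_i^{\pm1}]$ takes values in $\sR$ at $K_i=v^{(\lambda,\alpha_i)}$ for all generic $\lambda$, then $g\in\sR[K_i^{\pm1}]$.
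\end{itemize}
Indeed, the leading coefficient of a pole of $g$ would vanish at the points $(e^{\pi\iota\sh(\lambda,\alpha_i)})_i$. These are dense in the torus, because $\sh\ne0$.

\begin{proposition}\hfill
\begin{enumerate}
\item For generic $\lambda$, the action identifies $\bL^-_\beta$ with $M(\lambda)[\lambda-\beta]_\sR$, and $\bL^+_\beta$ with its dual.
\item The lattices $\bL^+_\beta$ and $\bL^-_\beta$ are dual under $\langle\cdot,\cdot\rangle$.
\item A basis of $\bL^\pm_\beta$ is also a basis of the corresponding lattice at every point close to $\sh$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The module $M(\lambda)$ is simple and has no resonant weights. By Proposition \ref{ss:key}, it is generated by $m_\lambda$ over $U^-_\sh$, and its only $U^+_\sh$--singular vectors are the multiples of $m_\lambda$. Both maps are therefore surjective modulo $\tau-\sh$, and Nakayama's lemma applies.

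(2) Write $\Theta_\beta=\sum\theta_{ab}\,x_a\otimes y_b$ in bases of $\bL^-_\beta$ and $\bL^+_\beta$. Applying $\sS$ to $m_\lambda\otimes M(\lambda)[\lambda-\beta]$ and using (1) gives $\theta_{ab}\in\sR$. The inverse matrix has entries $\langle y_b,x_a\rangle$. Since $y_bx_am_\lambda\in\sR m_\lambda$, these lie in $\sR$ by $(*)$ and (Q2).

(3) By Proposition \ref{ss:convergence}, the $x_a,y_b$ are regular at all points close to $\sh$. Their pairing matrix remains invertible there, so the claim follows from (2) at those points.
\end{proof}

\subsection{A criterion for regularity}\label{ss:criterion}

\begin{lemma}
A homogeneous element $u=\sum_\beta u_\beta$ of $\bD_\IK$ is regular if and only if $u_\beta\in\bL^-\,\sR[K_i^{\pm1}]\,\bL^+_\beta$ for all $\beta$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. For the converse, we may assume by induction that $u_\gamma=0$ for $\gamma<\beta$. Write $u_\beta=\sum x_ag_{ab}y_b$ in bases of $\bL^\mp$. For generic $\lambda$, the matrix of $u$ on $M(\lambda)[\lambda-\beta]$, in the bases given by Proposition \ref{ss:duality}(1), is the value of $(g_{ab})$ at $\lambda$. Now apply $(*)$.
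\end{proof}

\subsection{The functor $\sF_\sh$}\label{ss:functor}
By Lemma \ref{ss:criterion}, $\bL$ is the algebra of all regular elements of $\bU_\IK$. Reducing $V_\sR$ modulo $\tau-\sh$ defines an exact functor $\sF_\sh:\cO\to\cO_\sh$, which is the identity on $\h$--modules.

\begin{proposition}
The elements $\QW(p)$ define an action of $\Pw$ on every module in $\cO_\sh$. On $\sF_\sh(V)$, this action is $\Mon_\sh$. The restriction of $\sF_\sh$ to each $\cO^c$ is fully faithful.
\end{proposition}

\begin{proof}
The element $\QW(p)$ acts by the entire function $\Mon_\tau(p)$, hence is regular. By Lemma \ref{ss:criterion}, $\QW$ takes values in the algebra of homogeneous series with terms in $\bL^-\sR[K_i^{\pm1}]\bL^+_\beta$, and this algebra acts on $\cO_\sh$. The last statement is Proposition \ref{ss:key}(3).
\end{proof}

\subsection{The quantum Casimir}\label{ss:qcas}
By (Q3), $\bC$ acts on $M(\lambda)[\nu]_\IK$ and $M^\vee(\lambda)[\nu]_\IK$ by $v^{2(c(\lambda)-c(\nu))}$. The proof of Lemma \ref{ss:criterion} only involves Verma modules, so $\bC$ is regular and acts on $\cO_\sh$. Regard the polynomial $c(\cdot)$ as an element of $U\h$. Then
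\[\zeta=\bC\cdot\exp\bigl(2\pi\iota\sh\,c(\cdot)\bigr)\]
is a natural endomorphism of the modules in $\cO_\sh$. It acts on $\sF_\sh(M(\lambda))$ and $\sF_\sh(M^\vee(\lambda))$ by $e^{2\pi\iota\sh c(\lambda)}$. The next lemma is the usual Casselman--Osborne argument.

\begin{lemma}\hfill
\begin{enumerate}
\item If $\zeta$ has generalised eigenvalue $e^{2\pi\iota\sh c}$ on $N\in\cO_\sh$, then $H^\bullet(N,\nu)$ and $H_\bullet(N,\nu)$ vanish unless $\sh(c-c(\nu))\in\IZ$.
\item If $V\in\cO^c$, then $H^\bullet(V,\nu)$ and $H_\bullet(V,\nu)$ vanish unless $c(\nu)=c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Resolve $N$ by coinduced (resp.\ induced) modules, and pass to the direct summand on which $\zeta$ has the given generalised eigenvalue. This is still an acyclic resolution. On $H^0(-,\nu)$ and $H_0(-,\nu)$, the only eigenvalue of $\zeta$ is $e^{2\pi\iota\sh c(\nu)}$, which proves (1). For (2), use $C$ instead of $\zeta$.
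\end{proof}

\section{Truncated modules}\label{s:trunc}

This section applies to both $U\g$ and $U_\sh$.

\subsection{$\Gamma$--modules}\label{ss:trunc}
Let $\Gamma$ be a subset of a coset of $\sQ$ such that $\Gamma+\sQ_+\subset\Gamma$. A \emph{$\Gamma$--module} is an $\h$--module $N=\bigoplus_{\nu\in\Gamma}N[\nu]$ as in \ref{ss:O}, with actions of $U^+$ and $U^-$ compatible with that of $\h$, subject to the following condition. If $x\in U^-_\beta$, $y\in U^+$, $n\in N[\nu]$ and $\nu-\beta\in\Gamma$, then $y(xn)$ is obtained by applying to $n$ the normally ordered expression of $yx$.

These objects form an abelian category. Any module $V$ in category $\cO$ restricts to a $\Gamma$--module $V|_\Gamma$.

\begin{lemma}
Every $\Gamma$--submodule of $V|_\Gamma$ is the restriction of a submodule of $V$. Every $\Gamma$--module is the restriction of a module in category $\cO$. The functor $\sF_\sh$ induces a functor from classical to quantum $\Gamma$--modules.
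\end{lemma}

\begin{proof}
A $\Gamma$--submodule $Z$ generates the submodule $U^-Z$, whose restriction is $Z$. For the second claim, apply the first to the kernel of the multiplication map $(U^-\otimes N)|_\Gamma\to N$. For the third, apply it to the graph of a morphism $V|_\Gamma\to V'|_\Gamma$, and recall that $\g$--submodules of $V\oplus V'$ are stable under $U_\sh$.
\end{proof}

\subsection{Adding a weight}\label{ss:glue}
Let $\nu\notin\Gamma$ be such that $\Gamma$ contains all weights $>\nu$, and set $\Gamma'=\Gamma\cup\{\nu\}$. For a $\Gamma$--module $N$, the terms of positive degree of the bar complexes at $\nu$ are defined. Hence so are the groups $H^j(N,\nu)$ and $H_j(N,\nu)$ for $j\ge2$, with their long exact sequences, and the $\h$--modules
\[N_!=\coker(C_2\to C_1),\qquad\qquad N_*=\ker(C^1\to C^2).\]
If $N$ is a $\Gamma'$--module, there are exact sequences
\begin{gather*}
0\to H_1(N,\nu)\to N_!\to N[\nu]\to H_0(N,\nu)\to0,\\
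0\to H^0(N,\nu)\to N[\nu]\to N_*\to H^1(N,\nu)\to0.
\end{gather*}
The composite $\theta:N_!\to N_*$ sends $x\otimes n$ to the cochain $y\mapsto yxn$. By normal ordering, it only depends on $N|_\Gamma$.

\begin{lemma}\hfill
\begin{enumerate}
\item Extensions of a $\Gamma$--module $N$ to $\Gamma'$ are the same as factorisations of $\theta$ through a finite--dimensional $\h$--module of generalised weight $\nu$. Extensions of morphisms are the same as maps of factorisations.
\item Let $N,N'$ be $\Gamma'$--modules. Assume that $H_j(N,\nu)=0$ for $j=0,1$, or that $H^j(N',\nu)=0$ for $j=0,1$. Then every morphism $N|_\Gamma\to N'|_\Gamma$ extends uniquely to $\Gamma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A map $N_!\to N[\nu]$ is an extension of the action of $U^-$, and a map $N[\nu]\to N_*$ is an extension of that of $U^+$. The new commutation relations say that their composite is $\theta$. This proves (1). Part (2) follows, since either $N_!\cong N[\nu]$ or $N'[\nu]\cong N'_*$.
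\end{proof}

In particular, an isomorphism over $\Gamma$ extends to an isomorphism over $\Gamma'$ if $H^0,H^1$ vanish at $\nu$ for both modules, or if $H_0,H_1$ do.

\section{Comparison of cohomology}\label{s:comparison}

\subsection{The comparison theorem}\label{ss:comparison}

\begin{theorem}
Let $\sh\notin\IQ_{\le0}$.
\begin{enumerate}
\item The $\sR$--algebra $\bL^-$ of regular elements is generated by the $F_i^{(n)}$.
\item Let $V\in\cO^c$ and $k=\sh(c-c(\nu))$. Then
\begin{align*}
H^\bullet(\sF_\sh(V),\nu)&\cong H^\bullet(V,\nu)\qquad\text{if }k\notin\IZ_{>0},\\
H_\bullet(\sF_\sh(V),\nu)&\cong H_\bullet(V,\nu)\qquad\text{if }k\notin\IZ_{<0}.
\end{align*}
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Say that $\nu$ has \emph{depth} $\le d$ in $V$ if $V[\nu+\beta]=0$ whenever $\beta\in\sQ_+$ has height $>d$. We prove (1) in heights $\le d$ and (2) in depth $\le d$ together, by induction on $d$, for all $\sh\notin\IQ_{\le0}$ at once. The case $d=0$ is trivial. Assume from now on that both statements hold for $d-1$.

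\subsection{Shifting the parameters}\label{ss:shift}
Fix $\sh$, a weight $\lambda$, and $\nu=\lambda-\beta$ with $\beta\in\sQ_+$ of height $d$. Set
\[\Pi=\{\mu\mid\nu<\mu\le\lambda\},\qquad\qquad\Gamma_\eta=\{\mu\mid\mu>\eta\}.\]
In \ref{ss:shift}--\ref{ss:walls}, truncated modules are over $U_\sh$, are $\h$--semisimple, and have weights $\le\lambda$.

Choose a $\IQ$--linear map $\pr:\IC\to\IQ$ with $\pr(1)=1$, and with $\pr(\sh)=0$ if $\sh\notin\IQ$. For $s\in\IR$, set
\[k(\mu)=\sh(c(\lambda)-c(\mu)),\qquad\qquad k_s(\mu)=\pr(k(\mu))+s\hgt(\lambda-\mu).\]
Call a $\Gamma$--module $N$ \emph{$s$--pure} if, for all $\mu\in\Gamma$,
\[H^\bullet(N,\mu)=0\ \text{ when }k_s(\mu)<0,\qquad H_\bullet(N,\mu)=0\ \text{ when }k_s(\mu)>0.\]

\begin{lemma}
Let $\mu\in\Pi$ satisfy $k_s(\mu)=0$. There are $s$--pure $\Gamma_\nu$--modules $\sM^s_\mu$ and $\sMv^s_\mu$, with weights $\le\mu$ and one--dimensional $\mu$--weight space, such that
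\[H_\bullet(\sM^s_\mu,\eta)=0=H^\bullet(\sMv^s_\mu,\eta)\]
for all $\eta\in\Gamma_\nu\setminus\{\mu\}$ with $k_s(\eta)=0$. If $\mu\ne\lambda$, they extend to $s$--pure modules over $\Gamma_\nu\cup\{\nu\}$.
\end{lemma}

\begin{proof}
Let $n>0$ be an integer such that $n\pr(\sh)$ and all $n\pr(\sh(\lambda,\alpha_i))$ are even integers, and let $m\in2\IZ$. Define $\sh'\notin\IQ_{\le0}$, and choose $\lambda'$, by
\[\sh'=\sh+n\pr(\sh),\qquad\sh'(\lambda',\alpha_i)=\sh(\lambda,\alpha_i)+n\pr(\sh(\lambda,\alpha_i))+m.\]
Write $\eta'=\eta-\lambda+\lambda'$. Translation from $\sh$ to $\sh'$ fixes $v$. By the inductive hypothesis and Proposition \ref{ss:duality}(2), it identifies the lattices $\bL^\pm$ at $\sh$ and $\sh'$ in heights $<d$. Moreover, $K_i$ has the same value at $(\sh,\eta)$ and $(\sh',\eta')$. Hence $\sF_{\sh'}(M(\mu'))$, regraded by $\eta'\mapsto\eta$, is a truncated $U_\sh$--module $N$ on the weights $\eta$ with $\hgt(\mu-\eta)<d$. These include $\Gamma_\nu$, and also $\nu$ if $\mu\ne\lambda$.

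By \eqref{eq:c},
\[\pr\bigl(\sh'(c(\mu')-c(\eta'))\bigr)=(n+1)\bigl(k_{s'}(\eta)-k_{s'}(\mu)\bigr),\qquad s'=\frac m{n+1}.\]
By the inductive hypothesis for $\sh'$ and Lemma \ref{ss:qcas}(2), $H^\bullet(N,\eta)=0$ if this number is negative, and $H_\bullet(N,\eta)=0$ if it is positive. Now
\[k_{s'}(\eta)-k_{s'}(\mu)=k_s(\eta)+(s'-s)\hgt(\mu-\eta),\]
and the possible values of $s'$ are dense in $\IR$. Taking $s'$ slightly larger than $s$ gives $\sM^s_\mu$. Taking it slightly smaller gives $\sMv^s_\mu$.
\end{proof}

\subsection{Pure modules}\label{ss:pure}

\begin{lemma}
Let $s\in\IR$ and $\eta\in\Pi\cup\{\nu\}$.
\begin{enumerate}
\item The kernel, image and cokernel of a morphism of $s$--pure $\Gamma_\eta$--modules are $s$--pure.
\item Let $N$ be an $s$--pure $\Gamma_\eta$--module, with $N[\lambda]=0$ if $\eta=\nu$. For $j\ge2$, we have $H^j(N,\eta)=0$ if $k_s(\eta)<0$, and $H_j(N,\eta)=0$ if $k_s(\eta)>0$.
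\end{enumerate}
\end{lemma}

\begin{proof}
We use descending induction on $\eta$.

(1) Let $K,I,Z$ be the kernel, image and cokernel, and let $\mu\in\Pi$ satisfy $\mu>\eta$ and $k_s(\mu)<0$. As $K$ and $I$ are submodules of pure modules, $H^0(K,\mu)=0=H^0(I,\mu)$. Consequently $H^1(K,\mu)=0$. By (1) and (2) for $\mu$, $H^j(K,\mu)=0$ for $j\ge2$. The long exact sequences now give $H^\bullet(I,\mu)=0=H^\bullet(Z,\mu)$. If $k_s(\mu)>0$, argue dually, starting from $Z$.

(2) Assume that $k_s(\eta)<0$. List $\Pi$ by increasing height of $\lambda-\mu$, and use lexicographic induction on the sequence of dimensions of the $N[\mu]$. Let $\mu$ be the first weight with $N[\mu]\ne0$. Then $H^0(N,\mu)$ and $H_0(N,\mu)$ are both non--zero, so $k_s(\mu)=0$.

At every other weight, either $\sM^s_\mu$ has no homology or $N$ has no cohomology. By Lemma \ref{ss:glue}, there is a morphism $\sM^s_\mu\to N$ over $\Gamma_\eta$ which is non--zero in weight $\mu$. Its kernel and cokernel are pure by (1), and precede $N$ in the induction. Their groups $H^{\ge2}(-,\eta)$ therefore vanish, and so do those of $\sM^s_\mu$ by Lemma \ref{ss:shift}. The same then holds for the image, and hence for $N$. If $k_s(\eta)>0$, use a morphism $N\to\sMv^s_\mu$ instead.
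\end{proof}

\subsection{Crossing the walls}\label{ss:walls}

\begin{lemma}
Let $j\ge3$. If $k(\nu)\in\IZ_{\le0}$, then $H^j(\sF_\sh(M^\vee(\lambda)),\nu)=0$. If $k(\nu)\in\IZ_{\ge0}$, then $H_j(\sF_\sh(M(\lambda)),\nu)=0$.
\end{lemma}

\begin{proof}
Assume that $k(\nu)\in\IZ_{\le0}$. Let $s_1<\dots<s_r$ be the negative values of $s$ for which $k_s$ vanishes somewhere on $\Pi\setminus\{\lambda\}$, and set $s_{r+1}=0$. The last remark in \ref{ss:glue} gives the following isomorphisms of $\Gamma_\nu$--modules.
\begin{itemize}
\item $\sMv^{s_1}_\lambda$ is the restriction of the module coinduced from $\IC_\lambda$, because $k_{s_1}\le0$ on $\Pi$.
\item $\sM^{s_a}_\lambda\cong\sMv^{s_{a+1}}_\lambda$, because the conditions $k_{s_a}\ge0$ and $k_{s_{a+1}}>0$ are equivalent on $\Pi\setminus\{\lambda\}$.
\item $\sMv^0_\lambda$ is the restriction of $\sF_\sh(M^\vee(\lambda))$, by the inductive hypothesis.
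\end{itemize}
It is therefore enough to prove that $H^j(\sM^s_\lambda,\nu)\cong H^j(\sMv^s_\lambda,\nu)$ for $s<0$ and $j\ge3$.

By Lemma \ref{ss:glue}, there is a morphism $\sM^s_\lambda\to\sMv^s_\lambda$ which is bijective in weight $\lambda$. Since $k_s(\nu)<0$, Lemma \ref{ss:pure} shows that $H^{\ge2}(-,\nu)$ vanishes on its kernel and cokernel. This gives the required isomorphism.

The second statement is proved in the same way. One uses the positive walls, which join $\sM^0_\lambda\cong\sF_\sh(M(\lambda))|_{\Gamma_\nu}$ to the module induced from $\IC_\lambda$.
\end{proof}

\subsection{Acyclicity}\label{ss:acyclic}

\begin{proposition}
If $k(\nu)\notin\IZ_{>0}$, then $H^\bullet(\sF_\sh(M^\vee(\lambda)),\nu)=0$. If $k(\nu)\notin\IZ_{<0}$, then $H_\bullet(\sF_\sh(M(\lambda)),\nu)=0$.
\end{proposition}

\begin{proof}
We prove the first statement, the second being dual. By Lemma \ref{ss:qcas}(1), we may assume that $k(\nu)\in\IZ_{\le0}$. By Propositions \ref{ss:convergence} and \ref{ss:duality}(3), the bar complexes of $\sF_\tau(M^\vee(\xi))$ in weight $\xi-\beta$ form a bounded complex of holomorphic vector bundles near $(\tau,\xi)=(\sh,\lambda)$.

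By Proposition \ref{ss:key}(1) and Lemma \ref{ss:walls}, the fibre at $(\sh,\lambda)$ has cohomology only in degrees $1$ and $2$. After splitting off contractible summands, the complex is therefore locally a single map of vector bundles $\delta$, which vanishes at $(\sh,\lambda)$. We must show that its source and target are zero.

For $0<\gamma\le\beta$, set $\ell_\gamma=\tau(c(\xi)-c(\xi-\gamma))$. The fibre at $(\tau,\xi)$ is acyclic if $\ell_\beta\notin\IZ$, by Lemma \ref{ss:qcas}(1). It is also acyclic if no $\ell_\gamma$ is a positive integer. Indeed, by Proposition \ref{ss:key}(1), the map from $\sF_\tau(M^\vee(\xi))$ to the module coinduced from $\IC_\xi$ is then injective in weights $\ge\xi-\beta$, hence bijective there.

Near $(\sh,\lambda)$, $\delta$ is therefore invertible outside a finite union of sets
\[\{\ell_\beta=k(\nu)\}\cap\{\ell_\gamma=m\},\qquad m\in\IZ_{>0}.\]
By \eqref{eq:c}, the $\ell_\gamma$ are linear forms in the coordinates $(\tau,\tau\xi)$. If $\ell_\gamma$ is proportional to $\ell_\beta$, then $\gamma$ is the same multiple of $\beta$, so the ratio is positive and the set is empty. Otherwise it has codimension $2$. Thus $\delta$ is a square matrix whose determinant does not vanish on any hypersurface. Since $\delta(\sh,\lambda)=0$, its size is zero.
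\end{proof}

\subsection{Proof of Theorem \ref{ss:comparison}(2) in depth $d$}\label{ss:proof2}
Let $\nu$ have depth $\le d$ in $V\in\cO^c$, and assume that $k\notin\IZ_{>0}$. Let $I\supset V$ be the component in $\cO^c$ of the module coinduced from $V$. It has a finite filtration in which each quotient either has no weights $\ge\nu$, or is a module $M^\vee(\mu)$, with $\mu\ge\nu$ a weight of $V$ and $c(\mu)=c$. By Proposition \ref{ss:acyclic} and the inductive hypothesis, both $I$ and $\sF_\sh(I)$ have no higher cohomology in weight $\nu$.

The depth of $\nu$ in $I/V$ is again at most $d$. Iterating gives a resolution $I^\bullet$ of $V$ which computes both the classical and the quantum cohomology in weight $\nu$. The complexes $H^0(I^\bullet,\nu)$ and $H^0(\sF_\sh(I^\bullet),\nu)$ coincide by Proposition \ref{ss:key}(1). For homology, use induced modules and Proposition \ref{ss:key}(2).

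\subsection{Proof of Theorem \ref{ss:comparison}(1) in height $d$}
Let $\mathbf A\subset\bU^-_\IK$ be the $\sR$--algebra generated by the $F_i^{(n)}$, and let $\hgt\beta=d$. If $\beta=\alpha_i$, Proposition \ref{ss:key}(2) gives $\bL^-_{\alpha_i}m_0=\sR f_im_0$ in $M(0)$. Hence $\bL^-_{\alpha_i}=\sR F_i$ by \eqref{eq:norm}, and $\bL^+_{\alpha_i}=\sR\bar E_i$ by duality.

Let now $d\ge2$. We apply \ref{ss:proof2} to the trivial module in weight $-\beta$, for which
\[k=\sh\bigl((\rho,\beta)-\tfrac12(\beta,\beta)\bigr).\]
The group $H_1$ is the space of indecomposables of $U^-_{\sh,\beta}$, and $H^1$ is dual to that of $U^+_{\sh,\beta}$. There are three cases.

\smallskip
\emph{Case 1: $\beta=d\alpha_i$.} Then $k=\sh d_id(1-d)\notin\IZ_{\ge0}$, so $H^1=0$. By Nakayama's lemma and induction, $\bL^+_\beta=\sR\bar E_i^d$. By (Q2), its dual is $\sR F_i^{(d)}$.

\smallskip
In the remaining cases, $\beta$ is not a multiple of a simple root. Hence $\mathbf A_\beta\subset\bL^-_\beta$ by induction.

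\smallskip
\emph{Case 2: $\beta(h_i)\le0$ for all $i$.} Then $(\beta,\beta)\le0$, so $k\notin\IZ_{\le0}$ and $H_1=0$. Thus $\bL^-_\beta$ is spanned by products of elements of smaller height, and equals $\mathbf A_\beta$.

\smallskip
\emph{Case 3: $\beta(h_i)>0$ for some $i$.} If $\lambda$ is dominant integral, then $c(\lambda)-c(\mu)\in\IZ_{>0}$ for all weights $\mu\ne\lambda$ of $L(\lambda)$ \cite[Prop.~11.4]{Kac}. Proposition \ref{ss:key}(2) therefore gives
\begin{equation}\label{eq:gen}
L(\lambda)_\sR=\bL^-m_\lambda.
\end{equation}
When $\lambda(h_i)=1$, it follows that $T_im_\lambda=-v_iF_im_\lambda$ generates $L(\lambda)[\lambda-\alpha_i]_\sR$. By Theorem \ref{ss:formal}(3), the series $a_i$ of \ref{ss:convergence} is thus meromorphic, and is a unit of $\sR$. Consequently, $T_i$ is an automorphism of $L(\lambda)_\sR$ for every dominant integral $\lambda$. It is also an automorphism of $\mathbf Am_\lambda$, which is stable under all $E_i^{(n)},F_i^{(n)}$ \cite[19.3]{Lu}.

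Choose $\lambda$ with $\lambda(h_i)=0$ and $\lambda(h_j)\ge d$ for $j\ne i$. Since $s_i\beta<\beta$, the lattices \eqref{eq:gen} and $\mathbf Am_\lambda$ agree in weight $\lambda-s_i\beta$, hence also in weight $\lambda-\beta$. The annihilator of $m_\lambda$ in $\bU^-_{\IK,\beta}$ is $(\bU^-_\IK F_i)_\beta$ \cite[3.5.6, 6.2.3]{Lu}. Modulo $\mathbf A_\beta$, any element of $\bL^-_\beta$ is therefore of the form
\[x=\sum_{n=1}^mx_nF_i^{(n)},\qquad r_i(x_n)=0.\]
By (Q1) and Lemma \ref{ss:criterion}, $r_i$ preserves $\bL^-$. Applying $r_i^m$ shows that $x_m$ lies in $\bL^-_{\beta-m\alpha_i}=\mathbf A_{\beta-m\alpha_i}$. Subtracting $x_mF_i^{(m)}$ and iterating gives $x\in\mathbf A_\beta$.

This completes the induction, and the proof of Theorem \ref{ss:comparison}.\qed

\section{The monodromy theorem}\label{s:main}

\subsection{Proof of Theorem \ref{ss:main} for $\sh\notin\IQ_{\le0}$}
By Theorem \ref{ss:comparison}(1) and Proposition \ref{ss:duality}(2), the algebra of regular elements is the form $\bL$ defined in \ref{ss:mixed}. Proposition \ref{ss:functor} then gives (1), (2) and full faithfulness. By Theorem \ref{ss:comparison}(2) and Lemma \ref{ss:qcas}(2), $\sF_\sh(V)$ satisfies \eqref{eq:window} for every $V\in\cO^c$, and in fact for all $j\ge0$.

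It remains to prove essential surjectivity. Let $N\in\cO^c_\sh$. We may assume that its weights lie in a single cone $\lambda-\sQ_+$. Starting from the complement of this cone in $\lambda+\sQ$, we enlarge $\Gamma$ one weight at a time, by increasing height of $\lambda-\nu$.

Suppose that $N|_\Gamma=\sF_\sh(V)$, where $V$ is a classical $\Gamma$--module on which $C$ has generalised eigenvalue $c$. By Lemma \ref{ss:trunc}, any truncated module with this eigenvalue is the restriction of an object of $\cO^c$, so Theorem \ref{ss:comparison} applies to it. Let $\nu$ be the next weight, and $\Gamma'=\Gamma\cup\{\nu\}$.

Assume first that $c(\nu)\ne c$. Let $V'$ be any extension of $V$ to $\Gamma'$ with Casimir eigenvalue $c$. By \eqref{eq:window}, either $H^0,H^1$ vanish at $\nu$ for both $\sF_\sh(V')$ and $N$, or $H_0,H_1$ do. By \ref{ss:glue}, the identity over $\Gamma$ extends to an isomorphism $\sF_\sh(V')\cong N|_{\Gamma'}$.

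Assume next that $c(\nu)=c$. Then every extension of $V$ to $\Gamma'$ has generalised Casimir eigenvalue $c$. Indeed, a power of $C-c$ maps its $\nu$--weight space to singular vectors, on which $C-c$ is nilpotent. Let $V^!\to V^*$ be the extensions with $\nu$--weight spaces $V_!$ and $V_*$. The groups $H_0,H_1$ of $V^!$ and $H^0,H^1$ of $V^*$ vanish at $\nu$. By Theorem \ref{ss:comparison}(2), the same holds after applying $\sF_\sh$. We obtain isomorphisms
\[N_!\xrightarrow{\ \sim\ }V_!,\qquad\qquad V_*\xrightarrow{\ \sim\ }N_*.\]
They identify the quantum and classical maps $\theta$, since $\sF_\sh(V^!)\to\sF_\sh(V^*)$ is a morphism.

The factorisation $N_!\to N[\nu]\to N_*$ therefore defines a classical extension $V'$ of $V$, together with morphisms $V^!\to V'\to V^*$. Applying $\sF_\sh$ to these morphisms shows that $\sF_\sh(V')$ is given by the same factorisation as $N$. Hence $\sF_\sh(V')=N|_{\Gamma'}$.

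Passing to the limit, we obtain $V\in\cO^c$ with $\sF_\sh(V)=N$.\qed

\subsection{Proof of Theorem \ref{ss:main} for $\sh\in\IQ_{<0}$}
Restricted duality $N\mapsto N^\vee$, with the action twisted by $\varpi$, is an anti--equivalence $\cO_{-\sh}\to\cO_\sh$. It preserves weights and exchanges homology with cohomology. It therefore takes $\cO^c_{-\sh}$ onto $\cO^c_\sh$.

The map $\varpi$ commutes with the $T_i$, and $\varpi(\bC_i)=\bC_i^{-1}$ by (Q3). Thus $\varpi(\QW(p))=\QW(p)^{-1}$. It follows that $\QW$ is defined on $N^\vee$, and is contragredient to the action on $N$.

Similarly, the Chevalley anti--involution fixes $C$ and each $\mathcal K_\alpha$. Hence $V\mapsto V^\vee$ preserves $\cO^c$, and $\Mon_\sh$ on $V$ is contragredient to $\Mon_{-\sh}$ on $V^\vee$. The functor $\sF_\sh(V)=\sF_{-\sh}(V^\vee)^\vee$ then has all the required properties.\qed

\subsection{Highest weight modules}\label{ss:hw}

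\begin{corollary}
Let $\sh\ne0$ and $\lambda\in\h^*$. Let $V$ be $M(\lambda)$ (resp.\ $L(\lambda)$), and let $\mathbf V$ be the Verma (resp.\ simple) $\bU_\IK$--module of highest weight $v^\lambda$. Define $\mathcal V\subset\mathbf V$ by $\mathcal V[\lambda]=\sR m_\lambda$ and, for $\nu<\lambda$, by
\[\mathcal V[\nu]=\begin{cases}
\{x\in\mathbf V[\nu]\mid\bL^+_\beta x\subset\mathcal V[\nu+\beta]\text{ for all }\beta>0\}&\text{if }\sh(c(\lambda)-c(\nu))\in\IZ_{<0},\\[3pt]
\sum_{\beta>0}\bL^-_\beta\,\mathcal V[\nu+\beta]&\text{otherwise.}
\end{cases}\]
Then $\sF_\sh(V)\cong\mathcal V/(\tau-\sh)\mathcal V$. In particular, the monodromy of the Casimir connection on $V$ is the action $\QW$ on this quotient.
\end{corollary}

\begin{proof}
By construction, $\sF_\sh(V)$ is the reduction of the lattice $V_\sR$ in the $\bU_\IK$--module $V_\IK$. This module is generated by $m_\lambda$, and has no other singular vectors if $V=L(\lambda)$, since these maximal rank conditions hold at $\tau=0$. Thus $V_\IK\cong\mathbf V$.

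In the first case of the recursion, $H^0(\sF_\sh(V),\nu)=0$. Equivalently, $V[\nu]_\sR$ contains every vector which $\bL^+_{>0}$ maps into $V_\sR$. In the second case, $H_0(\sF_\sh(V),\nu)=0$ and Nakayama's lemma applies. Hence $V_\sR=\mathcal V$.
\end{proof}

\subsection{Irrational parameters}
Let $\sh\notin\IQ$. Then no weight in $\sQ$ is resonant for $c=0$. By Theorem \ref{ss:comparison}(2) for the trivial module, $U^\pm_\sh$ has the same number of minimal generators and relations as $U\n^\pm$ in each weight. The Serre relations present $U\n^\pm$, and their $q$--analogues hold in $U^\pm_\sh$, so the latter present $U^\pm_\sh$. Thus $U_\sh$ is the Drinfeld--Jimbo algebra, as stated in \ref{ss:main}.

\subsection{An example}\label{ss:example}
The following shows that the sign conditions cannot be omitted. Let $\g=\mathfrak{sl}_3$ and $\sh\notin\IQ$. Write $\lambda_i=\lambda(h_i)$ and $\nu=\lambda-\alpha_1-\alpha_2$, and take $\lambda$ generic on the line
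\[\sh(c(\lambda)-c(\nu))=\sh(\lambda_1+\lambda_2+1)=-1.\]
On the two--dimensional space $M(\lambda)[\nu]$, the three residues $\sh\mathcal K_\alpha$ have rank one. Their traces are $\sh(\lambda_1+1)$, $\sh(\lambda_2+1)$ and $\sh(\lambda_1+\lambda_2)$, none of which is an integer. A single--valued flat section therefore has exponent $0$ along each root hyperplane, and extends holomorphically to $\h$. It is homogeneous of degree $-1$, hence is zero. Thus $\Mon_\sh$ has no invariant vector in weight $\nu$.

On the other hand, the quantum Verma module has Shapovalov determinant $[\lambda_1][\lambda_2][\lambda_1+\lambda_2+1]$ in weight $\nu$, and only the last factor vanishes. It therefore contains a singular vector of weight $\nu$, which is fixed by $\QW(\Pw)$. The two actions are not equivalent.

Now replace $\lambda_1$ by $\lambda_1+2/\sh$. This does not change $q^\lambda$, but replaces $-1$ by $+1$. By Corollary \ref{ss:hw}, the monodromy in weight $\lambda-\alpha_1-\alpha_2$ is now the action $\QW$ on the quantum Verma module, and does have an invariant vector.

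\begin{thebibliography}{FMTV}

\bibitem[AT]{AT} A. Appel and V. Toledano Laredo, \emph{Pure braid group actions on category $\mathcal O$ modules}, Pure Appl. Math. Q. \textbf{20} (2024); first posted on arXiv in August 2022.

\bibitem[AT2]{AT2} A. Appel and V. Toledano Laredo, \emph{Monodromy of the Casimir connection of a symmetrisable Kac--Moody algebra}, Invent. Math. \textbf{236} (2024); arXiv:1512.03041.

\bibitem[BJL]{BJL} W. Balser, W. B. Jurkat and D. A. Lutz, \emph{A general theory of invariants for meromorphic differential equations, I, II}, Funkcial. Ekvac. \textbf{22} (1979).

\bibitem[Be]{Be} R. Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$--structures on derived categories of coherent sheaves}, Invent. Math. \textbf{166} (2006); arXiv:math/0403003.

\bibitem[CF]{CF} L. Chen and Y. Fu, \emph{An extension of the Kazhdan--Lusztig equivalence}, arXiv:2111.14606.

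\bibitem[EV]{EV} P. Etingof and A. Varchenko, \emph{Periodic and quasi--motivic pencils of flat connections}, arXiv:2401.00636.

\bibitem[FMTV]{FMTV} G. Felder, Y. Markov, V. Tarasov and A. Varchenko, \emph{Differential equations compatible with KZ equations}, Math. Phys. Anal. Geom. \textbf{3} (2000).

\bibitem[FS]{FS} M. Finkelberg and V. Schechtman, \emph{Microlocal approach to Lusztig's symmetries}, arXiv:1401.5885.

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{A conjectural extension of the Kazhdan--Lusztig equivalence}, arXiv:1810.09054.

\bibitem[Ka]{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem[Lo]{Lo} I. Losev, \emph{Quantum category O vs affine Hecke category}, arXiv:2310.03153.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[MV]{MV} R. MacPherson and K. Vilonen, \emph{Elementary construction of perverse sheaves}, Invent. Math. \textbf{84} (1986).

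\bibitem[MTL]{MTL} J. J. Millson and V. Toledano Laredo, \emph{Casimir operators and monodromy representations of generalised braid groups}, Transform. Groups \textbf{10} (2005); arXiv:math/0305062.

\bibitem[Sib]{Sib} Y. Sibuya, \emph{Perturbation of linear ordinary differential equations at irregular singular points}, Funkcial. Ekvac. \textbf{11} (1968).

\bibitem[Sit]{Si} Q. Situ, \emph{On the category $\mathcal O$ of a hybrid quantum group}, arXiv:2211.03130.

\bibitem[TL]{TL} V. Toledano Laredo, \emph{Quasi--Coxeter quasitriangular quasibialgebras and the Casimir connection}, arXiv:1601.04076.

\bibitem[TLX]{TLX} V. Toledano Laredo and X. Xu, \emph{Stokes phenomena, Poisson--Lie groups and quantum groups}, arXiv:2202.10298.

\bibitem[Xu]{Xu} X. Xu, \emph{Representations of quantum groups arising from the Stokes phenomenon}, arXiv:2012.15673.

\end{thebibliography}

\end{document}
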